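\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Multifractal Eigenvectors\\ at the Spin Quantum Hall Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that eigenvectors are multifractal at the localization transition of a two-dimensional model with nearest-neighbour hopping, the $SU(2)$ Chalker--Coddington network. On an $L\times L$ torus, the averaged inverse participation sums of the eigenvectors closest to zero energy satisfy $I_2\asymp L^{-2}\pi_2(L)^{-1}$ and $I_3\asymp L^{-4}\pi_2(L)^{-3}$, where $\pi_2$ is the two-arm probability of critical bond percolation. In particular, $I_3/I_2^2$ diverges as a power of $L$. The value $1/4$ of the two-arm exponent gives the predicted dimensions $D_2=7/4$ and $D_3=13/8$. We also show that the mean Shannon entropy of these eigenvectors lies between $(1+c)\log L$ and $(2-c)\log L$, so that they are neither localized nor ergodic. The entropy is not accessible through the known mapping to percolation, and its upper bound comes from a change of measure which detects resonances on all length scales. Under the one-eigenpair Kac--Rice law at zero energy, both participation sums are computed exactly in finite volume.
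\end{abstract}

\noindent\textbf{Keywords.} Anderson transition; multifractality; network models; inverse participation ratios; information dimension; percolation; Kac--Rice formula.

\medskip\noindent\textbf{Mathematics Subject Classification (2020).} 82B44, 60B20, 60K35.

\tableofcontents

\section{Introduction}

A normalized eigenvector $\psi$ of a disordered system defines a probability distribution $p(x)=|\psi(x)|^2$ on the sites. In an insulator it is carried by a bounded number of sites, and in a metal by a positive fraction of the volume. At a localization transition a third behaviour is expected \cite{Wegner,EM}. In a sample of side $L$, the averages of
\[
 I_q=\sum_xp(x)^q,\qquad \Ent=-\sum_xp(x)\log p(x)
\]
should scale as $L^{-(q-1)D_q}$ and $D_1\log L$, with dimensions $D_q$ that depend on $q$. Such states are called multifractal. The information dimension $D_1$ describes the set carrying the bulk of the norm, while larger values of $q$ probe increasingly rare peaks.

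The aim of this paper is to prove multifractality at the critical point of a model with finite-range hopping. We work with the standard network model of the spin quantum Hall transition \cite{CC,KHAC}, a random unitary operator on a planar lattice in symmetry class C.

\subsection{Background and motivation}

The Rosenzweig--Porter ensemble is the usual mean-field substitute for critical states. Its non-ergodic phase was established by von Soosten and Warzel \cite{vSW}. Fyodorov, M.~Shcherbina and T.~Shcherbina \cite{FSS} recently determined all its participation sums and its extreme weights by means of the one-eigenpair Kac--Rice law. There a single dimension governs every $q>1/2$, and $I_3/I_2^2$ stays bounded. They present that ensemble as a step towards the multifractality of systems with a spatial structure, which is the problem addressed here. In another direction, Keating and Uebersch\"ar \cite{KU} obtained a nonconstant spectrum for an averaged Fourier-space measure associated with point-like scatterers in dimensions $d\ge5$. We are not aware of a previous multifractality theorem for eigenvectors of a finite-range lattice model at its localization transition.

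The physics of the spin quantum Hall network is unusually well understood. Gruzberg, Ludwig and Read \cite{GLR} discovered that certain disorder averages coincide with averages over percolation hulls; see also \cite{BCC,Cardy}. Mirlin, Evers and Mildenberger \cite{MEM} extended this mapping to products of two and three Green functions at imaginary energy. Passing to eigenfunctions by a scaling argument, they predicted $D_2=7/4$ and $D_3=13/8$. The symmetry $q\leftrightarrow3-q$ of the moments of the local density of states is due to \cite{GLMZ}, and stationary scattering states of a point contact were used as multifractal observables in \cite{BWZ}. We use all these ideas, and we do not claim the mapping or the predicted values as new.

The mapping concerns Green functions rather than individual eigenvectors, and it yields $D_q$ only for $q=2,3$. The rest of the spectrum has been studied numerically, with $D_q\approx2-q/8$ \cite{MEM}. The two known values do not even exclude that the eigenvectors are ergodic apart from rare peaks of negligible total weight. Ruling this out is the main new step of the paper.

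\subsection{Main results and method}

The results are the following.
\begin{enumerate}
\item At the critical point, the averages of $I_2$ and $I_3$ over the eigenvectors nearest to zero energy are determined up to constant factors by the two-arm probability of percolation. No conditioning is involved.
\item The information dimension of the same eigenvectors is strictly between $1$ and $2$.
\item For every size and every coupling, the Kac--Rice law at zero energy satisfies $\E^{KR}I_2=\E\ell/\E\ell^2$ and $\E^{KR}I_3=1/\E\ell^2$, where $\ell$ is the length of the percolation hull through a given link.
\end{enumerate}

For the second result we compare the law of the disorder with the law biased by the local density of states at one link. An exact formula for the effect of weak absorption shows that, on each length scale, the biased law sees many more resonances than the original one. Graded absorbing walls make the different scales almost independent, and the entropy inequality then gives a fixed gain per scale. Comparing a disorder law with its size-biased version is a familiar strategy for directed polymers; see, e.g., \cite{Lacoin}.

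Section~\ref{s:model} defines the model and states the theorems. Section~\ref{s:exact} contains the exact identities and Section~\ref{s:res} the multiscale argument. The percolation estimates are proved in the Appendix.

\section{Model}\label{s:model}

Consider the square lattice on the torus $(\mathbb Z/L\mathbb Z)^2$. A \emph{link} is a pair formed by a vertex and an adjacent face. We draw it as the segment joining the midpoints of the two edges that meet at this corner, oriented with the vertex on its left. There are $M=4L^2$ links, and $|x-y|$ is the sup-distance between their midpoints. We fix a link $o$ and put $|x|=|x-o|$ and $B(R)=\{x:|x|\le R\}$.

Two links enter and two links leave the midpoint of each edge, called a \emph{node}. For $s\in(0,1)$, let $S$ be the orthogonal $M\times M$ matrix mapping the incoming pair of each node to the outgoing pair by
\[
 \begin{pmatrix}\sqrt{1-s}&\sqrt s\\-\sqrt s&\sqrt{1-s}\end{pmatrix}.
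\]
The diagonal entries correspond to continuing around the same vertex. The network operator on $\mathbb C^M\otimes\mathbb C^2$ is
\[
 U=hSg,\qquad h=\bigoplus_xh_x,\qquad g=\bigoplus_xg_x,
\]
with all $h_x,g_x$ independent and Haar distributed in $SU(2)$. Conjugation by $g$ gives the usual form with one random matrix per link. Since $-1\in SU(2)$, the placement of the signs in $S$ is immaterial. Thus the law of $U$ is invariant under lattice translations and rotations, which act transitively on the links.

The $2\times2$ blocks of $U$ are quaternions, that is, real multiples of $SU(2)$ matrices. For a quaternion $w$ we write $|w|^2=\det w$. The operator $U$ has an orthonormal eigenbasis of $M$ conjugate pairs with eigenvalues $e^{\pm i\theta_k}$, $\theta_k\in[0,\pi]$. Both members of the $k$th pair have the same weights $p_k(x)=\|\psi_k(x)\|^2$. In case of degeneracy, any measurable choice of such a basis may be used. We call $\theta_k$ the energy.

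Now open each edge independently with probability $s$. At a closed edge, continue each incoming link around the same vertex; at an open edge, make the other choice. This defines a permutation $\Pi$ of the links. Its cycles, called \emph{loops}, are the interfaces between open and dual clusters. Let $\gamma_x$ be the loop through $x$ and $\ell_x$ its length, and put $\ell=\ell_o$. We write $x\sim y$ if $\gamma_x=\gamma_y$.

Let $\pi_2(R)$ be the probability, on the plane and at $s=1/2$, that the loop through a given link reaches distance $R$. We set $\pi_2(R)=1$ for $R\le1$. Put
\[
 \delta_R=\frac1{R^2\pi_2(R)}.
\]
The letters $c,C$ denote positive constants that may change from line to line, and $\lesssim$, $\asymp$ denote bounds up to such constants. It is classical that $R^{-1+c}\lesssim\pi_2(R)\lesssim R^{-c}$; see the Appendix.

\subsection{Main results}

For $\Lambda\ge1$ let $n_\Lambda=\#\{k:\theta_k\le\Lambda\delta_L\}$. For a function $\Phi$ of the weights, define
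\[
 \langle\Phi\rangle=\frac1{\E n_\Lambda}\,\E\sum_{\theta_k\le\Lambda\delta_L}\Phi(p_k).
\]
In the next two theorems and their corollaries, $s=1/2$, $\Lambda$ is any fixed number larger than an absolute constant, and $L$ is large. The constants may depend on $\Lambda$.

\begin{theorem}[Inverse participation sums]\label{t:IPR}
We have $\E n_\Lambda\asymp1$, $\E n_\Lambda^2\lesssim1$, and
\[
 \langle I_2\rangle\asymp\frac1{L^2\pi_2(L)},\qquad
 \langle I_3\rangle\asymp\frac1{L^4\pi_2(L)^3}.
\]
In particular, $\langle I_3\rangle/\langle I_2\rangle^2\asymp1/\pi_2(L)\ge L^c$.
\end{theorem}

\begin{theorem}[Information dimension]\label{t:ent}
There are $c,C>0$ such that
\[
 \log\bigl(L^2\pi_2(L)\bigr)-C\le\langle\Ent\rangle\le(2-c)\log L .
\]
\end{theorem}

\begin{corollary}[Fractal dimensions]\label{c:dim}
If $\pi_2(R)=R^{-\varkappa+o(1)}$, then $D_2=2-\varkappa$ and $D_3=2-3\varkappa/2$. For $\varkappa=1/4$, every limit point $D_1$ of $\langle\Ent\rangle/\log L$ satisfies
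\[
 2>D_1\ge D_2=\frac74>D_3=\frac{13}8 .
\]
\end{corollary}

This is immediate from the theorems. The value $\varkappa=1/4$ was proved by Smirnov and Werner \cite{SW} for site percolation on the triangular lattice, using convergence of interfaces to $\mathrm{SLE}_6$. For bond percolation on $\mathbb Z^2$, the corresponding convergence is the subject of the recent preprint \cite{OAI}; see also \cite{DKLM}. We do not rely on these works. The value of $\varkappa$ enters only in Corollary~\ref{c:dim}, and all other statements are unconditional.

\begin{corollary}[Neither localized nor ergodic]\label{c:supp}
\emph{(i)} With probability at least $1-C/t$, every eigenvector with $\theta_k\le\Lambda\delta_L$ gives mass at most $(t\delta_L|A|)^{1/2}$ to every set $A$ of links. Here $\delta_L\le L^{-1-c}$.

\emph{(ii)} With probability at least $c$, one of these eigenvectors gives mass at least $c$ to a set of at most $L^{2-c}$ links.
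\end{corollary}

\begin{proof}
Part (i) follows from Markov's inequality for $\sum_kI_2(p_k)$ and the Cauchy--Schwarz inequality. For (ii), the deficits $\log M-\Ent(p_k)$ lie in $[0,\log M]$, and their sum over the window has mean at least $c\log L$. Since $\E n_\Lambda^2\lesssim1$, with probability bounded below one of them exceeds $2c'\log L$, for some $c'>0$. For this eigenvector the set $A=\{x:Mp_k(x)>L^{c'}\}$ has at most $ML^{-c'}$ elements. Moreover,
\[
 2c'\log L\le\sum_xp_k(x)\log(Mp_k(x))\le c'\log L+p_k(A)\log M.\qedhere
\]
\end{proof}

\paragraph{Physical origin of the entropy deficit.}
This paragraph is heuristic and is not used in the proofs. Theorem~\ref{t:IPR} alone is compatible with a spectrum $(q-1)D_q$ made of two linear pieces, equal to the ergodic value $2(q-1)$ up to $q=3/2$. Theorem~\ref{t:ent} excludes this for the following reason. A region of size $r$ has a level below $t\delta_r$ with probability of order $t^3$. Such a resonance amplifies an incoming wave by a factor $t^{-2}$ in intensity. Hence a point sampled from the wave sees the resonance with probability of order $t$. The discrepancy between $t$ and $t^3$ recurs on about $\log L$ scales.

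\medskip
The last result concerns the analogue of the Kac--Rice law of \cite{FSS}. The density of states vanishes at zero energy, so we define this law as a limit.

\begin{theorem}[Kac--Rice law]\label{t:KR}
Let $s\in(0,1)$ and $L\ge3$. For every continuous function $\Phi$ of the weights, the limit
\[
 \E^{KR}\Phi=\lim_{t\downarrow0}\frac{\E\sum_{\theta_k\le t}\Phi(p_k)}{\E\#\{k:\theta_k\le t\}}
\]
exists. For all links $x,y$,
\begin{equation}\label{KR}
 \E^{KR}\bigl[p(x)^2p(y)\bigr]=\frac{\PP(x\sim y)}{M\,\E\ell^2},\qquad
 \E^{KR}I_2=\frac{\E\ell}{\E\ell^2},\qquad \E^{KR}I_3=\frac1{\E\ell^2}.
\end{equation}
\end{theorem}

At $s=1/2$, Lemma~\ref{l:perc} shows that these sums have the orders given in Theorem~\ref{t:IPR}. For $s\ne1/2$, $\PP(x\sim y)$ decays exponentially by Kesten's theorem \cite{Kesten80}, and both sums stay bounded below. Thus \eqref{KR} displays the transition at $s=1/2$ found in \cite{KHAC,GLR}.

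\section{Exact identities}\label{s:exact}

For weights $a=(a_x)$ with $0\le a_x<1$, put $G_a=(1-aU)^{-1}$. For constant weights $z=e^{-\eta}$ write $G=G_z$. Unitarity gives
\begin{equation}\label{ward}
 G+G^*-1=(1-z^2)GG^* .
\end{equation}
The diagonal blocks of this operator are real scalars. They define the local density of states
\begin{equation}\label{rho}
 \rho_\eta(x)=(1-z^2)\sum_y|G(x,y)|^2=\sum_{k=1}^MP_\eta(\theta_k)p_k(x),\qquad
 P_\eta(\theta)=\frac{1-z^2}{|1-ze^{i\theta}|^2}.
\end{equation}
For $\eta\le2\pi$ and $\theta\in[0,\pi]$ we have $P_\eta(\theta)\asymp\eta/(\eta^2+\theta^2)$.

\subsection{Averaging over one link}

Fix $x$, and let $U'$ be $U$ with the block row and column $x$ deleted. Suppose $1-\zeta U'$ is invertible. Let $\varphi_\zeta$ be the $2M\times2$ matrix which equals $1$ at $x$ and solves $\zeta U\varphi_\zeta=\varphi_\zeta$ at all other links. Put $\cR(\zeta)=\zeta(Sg\varphi_\zeta)(x)$. Neither object depends on $h_x$, and both are quaternionic for real $\zeta$. Since $U$ is unitary,
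\begin{equation}\label{flux}
 1-\cR(\zeta)^*\cR(\zeta)=(1-|\zeta|^2)\varphi_\zeta^*\varphi_\zeta .
\end{equation}
Also $G(x,x)=(1-h_x\cR(z))^{-1}$, so that
\begin{equation}\label{poisson}
 \rho_\eta(x)=\frac{1-|\cR(z)|^2}{|1-h_x\cR(z)|^2}.
\end{equation}

If $w$ is Haar distributed and $0\le b<1$, then $|1-bw|^{-2}=\sum_{n\ge0}b^n\chi_n(w)$, where $\chi_n$ are the irreducible characters of $SU(2)$. Orthogonality and the Clebsch--Gordan rule give
\begin{equation}\label{haar}
 \E|1-bw|^{-2}=1,\qquad\E|1-bw|^{-4}=(1-b^2)^{-1},\qquad\E|1-bw|^{-6}=(1-b^2)^{-3}.
\end{equation}
Hence, with $\E_x$ denoting the average over $h_x$ alone,
\begin{equation}\label{weyl}
 \E_x\rho_\eta(x)^2=\E_x\rho_\eta(x),\qquad\E_x\rho_\eta(x)^3=1 .
\end{equation}

\subsection{Loop representation}

The next statement is a form of the mapping of \cite{GLR,BCC,MEM}. We include a proof, which follows the supersymmetric approach of \cite{GLR}.

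\begin{proposition}\label{p:map}
Every polynomial of degree at most two in the entries of $U(1-aU)^{-1}$ has the same mean for $U=hSg$ as for $U=h\Pi g$, with $\Pi$ independent of $h,g$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the product of the exterior and symmetric algebras over $\mathbb C^{2M}$, and let $\widehat U$ be the automorphism of $\mathcal F$ induced by $U$. For matrices $A,A'$ with $\|A\|<1$, we have
\[
 \frac{\det(1-A'U)}{\det(1-AU)}=\sum_{m,n\ge0}(-1)^m\Tr\Lambda^m(A'U)\,\Tr\mathrm{Sym}^n(AU).
\]
The series converges uniformly in $U$, and each term is linear in $\widehat U$. Take $A=a+\epsilon X$ and $A'=a+\epsilon'X'$. At $\epsilon=\epsilon'=0$, the derivatives $\partial_\epsilon$ and $-\partial_\epsilon\partial_{\epsilon'}$ of the ratio are $\Tr(XUG_a)$ and $\Tr(XUG_a)\Tr(X'UG_a)$. It therefore suffices to show that $\E\widehat U$ is the same in the two models. In other words, we need $P\widehat SP=\E P\widehat\Pi P$, where $P$ projects onto the $SU(2)^M$-invariant elements.

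Each link carries generators $\Phi=(\xi^1,\xi^2,b^1,b^2)$, with anticommuting $\xi$ and commuting $b$. Its invariants are spanned by $1$ and the two quadratic forms $\xi^1\xi^2$ and $\xi^1b^2-\xi^2b^1$. If $\sigma,\sigma'$ are any of these two forms, then $\sigma(\Phi)\sigma'(\Phi)=0$ identically. Write $\sigma(\Phi+t\Psi)=\sigma(\Phi)+t\sigma(\Phi,\Psi)+t^2\sigma(\Psi)$. The coefficient of $t^2$ in $(\sigma\sigma')(\Phi+t\Psi)=0$ gives
\begin{equation}\label{polar}
 -\sigma(\Phi,\Psi)\sigma'(\Phi,\Psi)=\sigma(\Phi)\sigma'(\Psi)+\sigma(\Psi)\sigma'(\Phi).
\end{equation}

At a node, $\widehat S$ replaces the incoming generators by $\alpha\Phi+\beta\Psi$ and $-\beta\Phi+\alpha\Psi$. Here $\Phi,\Psi$ belong to the outgoing links, $\alpha^2=1-s$ and $\beta^2=s$. The projection $P$ removes all terms of odd degree in a link. Thus $\sigma(\alpha\Phi+\beta\Psi)$ is projected to $\alpha^2\sigma(\Phi)+\beta^2\sigma(\Psi)$, and similarly for the other incoming link. By \eqref{polar}, the product $\sigma(\alpha\Phi+\beta\Psi)\sigma'(-\beta\Phi+\alpha\Psi)$ is projected to
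\[
 (\alpha^4+\alpha^2\beta^2)\sigma(\Phi)\sigma'(\Psi)+(\beta^4+\alpha^2\beta^2)\sigma(\Psi)\sigma'(\Phi)
 =\alpha^2\sigma(\Phi)\sigma'(\Psi)+\beta^2\sigma(\Psi)\sigma'(\Phi).
\]
In all cases we obtain the average of the two permutations with weights $1-s$ and $s$. Multiplying over the nodes completes the proof.
\end{proof}

The operator $h\Pi g$ is a direct sum of cyclic shifts along the loops, with independent Haar holonomies. For $x\sim y$, let $(y,x]$ be the arc of links following $y$ up to and including $x$; it is empty if $x=y$. Since $G_a=1+aUG_a$, Proposition~\ref{p:map} and \eqref{haar} give
\begin{align}
 \E|G_a(x,y)|^2&=\E\Bigl[\one_{x\sim y}\prod_{v\in(y,x]}a_v^2\Bigr],\label{G2}\\
 \E\rho_\eta(x)&=\E\bigl(1-z^{2\ell}\bigr),\label{dos}\\
 \E\rho_\eta(x)\rho_\eta(y)&=\E\bigl[\one_{x\not\sim y}(1-z^{2\ell_x})(1-z^{2\ell_y})+\one_{x\sim y}(1-z^{2\ell_x})\bigr].\label{rho2}
\end{align}

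\subsection{Proof of Theorem \ref{t:KR}}

Compare the coefficients of powers of $z$ in \eqref{rho} and \eqref{dos}. This shows that the measure $\E\sum_k\delta_{\theta_k}$ has density $(2M/\pi)\E\sin^2(\ell\theta)$ on $[0,\pi]$. Therefore
\begin{equation}\label{count}
 \E\#\{k:\theta_k\le t\}=\frac{2}{3\pi}M\,\E\ell^2\,t^3\,(1+o(1)),\qquad t\downarrow0 .
\end{equation}
In particular, $1$ is almost surely not an eigenvalue of $U$. It is then not an eigenvalue of $U'$ either, because a fixed vector of $U'$, extended by zero, is a fixed vector of $U$.

Fix $x$ and all the variables except $h_x$. Put $X_y=|\varphi_1(y)|^2$ and $T=\sum_yX_y$, so that $X_x=1$ and $\varphi_1^*\varphi_1=T$. By \eqref{flux}, $\cR(\zeta)$ is unitary for $|\zeta|=1$ near $1$, $\cR(1)\in SU(2)$, and $\cR(1)^*\cR'(1)=T$. For small $\theta$ and $\zeta=e^{-i\theta}$, the eigenvectors of $U$ with eigenvalue $e^{i\theta}$ are exactly the vectors $\varphi_\zeta v$ with $h_x\cR(\zeta)v=v$.

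The eigenphases of $h_x\cR(e^{-i\theta})$ start from $\pm\vartheta$ at $\theta=0$, where $\vartheta$ has density $(2/\pi)\sin^2\vartheta$. They decrease with speed $T+O(\theta)$. Thus, as $t\downarrow0$, there is at most one $\theta_k\le t$, and there is one with probability $(2/3\pi)(Tt)^3(1+o(1))$. Its weights tend to $X/T$. It follows that
\[
 t^{-3}\,\E_x\sum_{\theta_k\le t}p_k(x)^3\Phi(p_k)\longrightarrow\frac2{3\pi}\Phi(X/T).
\]
The left side is uniformly bounded, by \eqref{weyl} and the inequality $\sum_{\theta_k\le t}p_k(x)^3\lesssim(t\rho_t(x))^3$. So we may take the full expectation. Apply the result to the continuous function $\Phi/I_3$, sum over $x$, and use \eqref{count}. This proves that the limit $\E^{KR}\Phi$ exists. It also shows that
\[
 M\,\E\ell^2\;\E^{KR}\bigl[p(x)^3\Phi(p)\bigr]=\E\Phi(X/T).
\]
This identity of measures extends to nonnegative measurable $\Phi$. With $\Phi=\one_{p(x)>0}\,p(y)/p(x)$, the right side is $\E X_y$.

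It remains to show that $\E X_y=\PP(x\sim y)$. We have $\varphi_z=G_a(\cdot,x)$ for the weights $a_x=0$ and $a_v=z$, $v\ne x$. By \eqref{G2}, $\E|\varphi_z(y)|^2\to\PP(x\sim y)$ as $z\uparrow1$, and Fatou's lemma gives $\E T<\infty$.

To justify exchanging the limit and the expectation, choose $h_x=\cR(1)^{-1}$. Then $U\varphi_1=\varphi_1$, so \eqref{rho} and \eqref{poisson} yield
\[
 \frac{1+z}{(1-z)T}\le\rho_\eta(x)\le\frac2{1-|\cR(z)|}.
\]
Together with \eqref{flux}, this gives $\sum_y|\varphi_z(y)|^2\le4T$, and dominated convergence applies. The first identity in \eqref{KR} follows. The other two are obtained by summing it over all $x,y$ and over $x=y$. \hfill$\square$

\section{Resonance analysis}\label{s:res}

From now on $s=1/2$, $\eta=\delta_L$, $z=e^{-\eta}$ and $\rho=\rho_\eta$. We write $\E\rho$ for $\E\rho(o)$. Formulas \eqref{dos}, \eqref{rho2} and Lemma~\ref{l:perc} give
\begin{equation}\label{basic}
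 \E\rho\asymp\pi_2(L)\asymp\frac1{M\eta},\qquad
 \E\Bigl(\sum_x\rho(x)\Bigr)^2\lesssim\eta^{-2},\qquad
 \E\rho_{\lambda\eta}\lesssim\lambda^{1-c}\,\E\rho\quad(\lambda\ge1).
\end{equation}
For the last bound, use Lemma~\ref{l:perc}(c) with $R$ chosen so that $\delta_R\asymp\min(1,\lambda\eta)$. By \eqref{arms} and \eqref{deltas}, $\pi_2(R)/\pi_2(L)\lesssim(L/R)^{1-c}\lesssim\lambda^{1-c}$.

Put $\hat\rho=\rho/\E\rho$ and
\[
 \cD=\E\bigl[\hat\rho(o)\log\hat\rho(o)\bigr].
\]
This is the relative entropy of the biased law $\hat\rho(o)\,d\PP$ with respect to $\PP$. We show that $\cD\ge c\log L$.

\subsection{Resonances under the biased law}

Let $Q$ be the set of links in a square of side $r$, and let $\one_Q$ be the corresponding projection. For $\varepsilon\in(0,1)$ define
\[
 \Gamma_Q=\one_QG\one_Q,\qquad f_Q=\min\bigl\{1,(\varepsilon\delta_r\|\Gamma_Q\|)^2\bigr\}.
\]
By \eqref{G2} and Lemma~\ref{l:perc}(a), for any weights $a$, any $r\le L$ and any $A,A'\subset B(r)$,
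\begin{equation}\label{HS}
 \E\|\one_AG_a\one_{A'}\|_{\HS}^2\lesssim\min(|A|,|A'|)\,r^2\pi_2(r)^2 .
\end{equation}
In particular $\E f_Q\lesssim\varepsilon^2$. Under the biased law, the mean is at least of order $\varepsilon$.

\begin{lemma}\label{l:res}
There are $c_1,r_0,\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, let $L$ be large depending on $\varepsilon$, and suppose that $\cD\le\varepsilon^2\log L$. Then for each $r\in[r_0,\sqrt L]$ there is a square $Q\ni o$ of side $r$ such that
\[
 \E[\hat\rho(o)f_Q]\ge c_1\varepsilon .
\]
\end{lemma}

\begin{proof}
Take any square $Q$ of side $r$, and put $\Gamma=\Gamma_Q$, $\lambda=\varepsilon\delta_r$ and $Y=\sum_{x\in Q}\rho(x)$. We add absorption in $Q$ by setting
\[
 G^\lambda=(1-zU+\lambda\one_Q)^{-1},\qquad Y_\lambda=(1-z^2)\sum_{x\in Q}\sum_y|G^\lambda(x,y)|^2 .
\]

\emph{Step 1: a deterministic upper bound on the loss.}
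By \eqref{ward}, the operator $H=\Gamma+\Gamma^*-1$ on $Q$ is nonnegative, with trace $2Y$. The resolvent identity gives $\one_QG^\lambda=A^{-1}\one_QG$, where $A=1+\lambda\Gamma$. Hence
\[
 Y_\lambda=\tfrac12\Tr\bigl[H(AA^*)^{-1}\bigr],\qquad AA^*=1+\lambda(1+H)+\lambda^2\Gamma\Gamma^* .
\]
Thus $Y_\lambda\ge Y/(1+\lambda+2\lambda Y+\lambda^2\|\Gamma\|^2)$, and so
\begin{equation}\label{lossup}
 Y-Y_\lambda\le Y\bigl(\lambda+\min\{1,2\lambda Y\}+f_Q\bigr).
\end{equation}

\emph{Step 2: the mean loss is linear in $\varepsilon$.}
Let $D$ equal $d=(1+\lambda)^{-1}$ on $Q$ and $1$ elsewhere. Then $G^\lambda=G_{zD}D$, and \eqref{G2} gives
\[
 \E(Y-Y_\lambda)=\E\sum_{x\in Q}\sum_{j=0}^{\ell_x-1}(1-z^2)z^{2j}\bigl(1-d^{2m(x,j)}\bigr).
\]
Here $m(x,j)$ is the number of links of $Q$ among $x$ and its $j$ predecessors on $\gamma_x$.

All terms are nonnegative. We keep only the long loops of Lemma~\ref{l:perc}(d), for which $\eta\ell_x\asymp1$, and only $j\ge\ell_x/2$. For each such $x$, the factors $(1-z^2)z^{2j}$ then sum to at least $c$. Fix $m_0>0$ and cut a loop $\gamma$ into two halves. In each half, all but the first $\lfloor m_0\rfloor$ links of $Q$ satisfy $m(x,j)\ge m_0$ for every $j\ge\ell_x/2$. By Lemma~\ref{l:perc}(d),
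\begin{align*}
 \E(Y-Y_\lambda)&\gtrsim(1-d^{2m_0})\,\E\sum_{\gamma\text{ long},\ \gamma\cap Q\ne\emptyset}\bigl(|\gamma\cap Q|-2m_0\bigr)\\
 &\ge(1-d^{2m_0})\Bigl(cr^2\pi_2(L)-Cm_0\frac{\pi_2(L)}{\pi_2(r)}\Bigr).
\end{align*}
Choose $m_0$ to be a small constant multiple of $1/\delta_r$. Since $\E Y\asymp r^2\pi_2(L)$, we obtain, for an absolute constant $c_1>0$,
\begin{equation}\label{losslow}
 \E(Y-Y_\lambda)\ge4c_1\varepsilon\,\E Y .
\end{equation}

\emph{Step 3: conclusion.}
Put $\hat Y=Y/\E Y$. By convexity, $\E\hat Y\log\hat Y\le\cD$. Since $r\le\sqrt L$, we have $\delta_r\E Y\asymp\pi_2(L)/\pi_2(r)\lesssim L^{-2c}$. Splitting according to whether $\hat Y\le L^c$, we get
\[
 \E\bigl[\hat Y\min\{1,2\lambda Y\}\bigr]\lesssim L^{-c}+\frac{\cD+1}{\log L}.
\]
The left side is therefore at most $c_1\varepsilon$ if $\varepsilon_0$ is small and $L$ is large. Also $\lambda\le c_1\varepsilon$ if $r_0$ is large. Now \eqref{lossup} and \eqref{losslow} give $\E[\hat Yf_Q]\ge c_1\varepsilon$. Hence $\E[\hat\rho(x)f_Q]\ge c_1\varepsilon$ for some $x\in Q$, and a lattice symmetry moves $x$ to $o$.
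\end{proof}

\subsection{Decoupling of scales}

The operator $\Gamma_Q$ depends on the whole sample. We approximate it by an operator that depends only on an annulus, by making the rest of the sample perfectly absorbing. Our estimate would lose a factor $\log r$ for a sharp wall, so we increase the absorption gradually in space.

\begin{lemma}\label{l:wall}
There is a constant $K_0$ with the following property. Let $Q\ni o$ be a square of side $r\in[K_0,\sqrt L]$, and let $b\ge K_0$. There is an operator $\Gamma_Q^b$ depending only on the variables $h_v,g_v$ with $r/b<|v|\le br$ such that
\[
 \E\|\Gamma_Q-\Gamma_Q^b\|\lesssim b^{-c}\delta_r^{-1},\qquad\E\|\Gamma_Q^b\|^2\lesssim\delta_r^{-2}.
\]
The constraint $|v|>r/b$ is dropped if $r/b<K_0$, and the constraint $|v|\le br$ is dropped if $br>L/4$. If both are dropped, then $\Gamma_Q^b=\Gamma_Q$.
\end{lemma}

\begin{proof}
Put $Q'=Q\setminus B(16r/b)$, or $Q'=Q$ if the inner constraint is dropped. By \eqref{HS},
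\[
 \E\|\Gamma_Q-\one_{Q'}G\one_{Q'}\|\lesssim b^{-1}\delta_r^{-1}.
\]
We construct weights $a$ vanishing outside the annulus and set $\Gamma_Q^b=\one_{Q'}G_a\one_{Q'}$. The Neumann series shows that this operator has the required dependence, and \eqref{HS} gives the second bound. For the first bound we install the walls one after the other. The estimates below are not affected by the presence of the other wall.

\emph{The wall.} Define decreasing sets $V_0\supset V_1\supset\cdots$, and a larger set $V^*$, as follows:
\[
\begin{array}{llll}
 \text{inner wall:}&u=r/b,&V_i=B\bigl((1+2^{-i})u\bigr),&V^*=B(3u);\\[2pt]
 \text{outer wall:}&u=br,&V_i=B\bigl((1-2^{-i-1})u\bigr)^c,&V^*=B(u/3)^c.
\end{array}
\]
Put $\kappa_{-1}=0$ and $\kappa_i=16^i\delta_u$ for $i\ge0$. Let $I$ be the first index with $\kappa_{I-1}\ge1$, and redefine $\kappa_I=\infty$. Then $2^I\lesssim\sqrt u$, so the layers $V_{i-1}\setminus V_i$, $1\le i\le I$, have width at least $c\sqrt u$. In stage $i=0,\dots,I$ we set $a_v=ze^{-\kappa}$ on $V_i$ and increase $\kappa$ from $\kappa_{i-1}$ to $\kappa_i$.

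During stage $i$ we have $\partial_\kappa G_a=-G_a\one_{V_i}(G_a-1)$. As $Q'$ is disjoint from $V_i$,
\[
 \|\partial_\kappa(\one_{Q'}G_a\one_{Q'})\|\le\|\one_{Q'}G_a\one_{V_i}\|_{\HS}\,\|\one_{V_i}G_a\one_{Q'}\|_{\HS}.
\]
For $i\ge1$, let $\ell_i^*$ be the smallest number of links in a loop segment crossing the layer $V_{i-1}\setminus V_i$, and put $A_i=\exp(-2\kappa_{i-1}\ell_i^*)$. Put $A_0=1$. In \eqref{G2}, an arc between $Q'$ and $V_i$ crosses this layer, and each of its links in $V_i$ contributes a factor at most $e^{-2\kappa}$. An arc ending in $V_i$ has at least one such link. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{speed}
 \E\|\partial_\kappa(\one_{Q'}G_a\one_{Q'})\|\lesssim\sum_{x\in Q'}\E\Bigl[A_i\min\Bigl\{|\gamma_x\cap V_i|,\frac1{\sinh\kappa}\Bigr\}\Bigr].
\end{equation}

\emph{Stage $0$.} For the inner wall, Lemma~\ref{l:perc}(a) bounds the integral of \eqref{speed} by
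\[
 C\delta_uu^2r^2\pi_2(r)^2=Cr^2\pi_2(r)^2/\pi_2(u)\lesssim b^{-c}\delta_r^{-1}.
\]
For the outer wall, the integral is at most $Cr^2\int_0^{\delta_u}\E\min(\ell,1/\kappa)\,d\kappa$. Let $R=2^ju\le L$. By Lemma~\ref{l:perc}(c), the values of $\kappa$ between $\delta_{2R}$ and $\delta_R$ contribute $O(\pi_2(R))$ to the last integral. The remaining values satisfy $\kappa\lesssim\delta_L$ and contribute $O(\delta_L\E\ell)=O(\pi_2(L))$. The total is $O(r^2\pi_2(u))$, which is again $O(b^{-c}\delta_r^{-1})$.

\emph{Stages $i\ge1$.} The integral of $1/\sinh\kappa$ over each stage is bounded. The event that $\gamma_x$ meets $V^*$ depends only on nodes entered by a link outside $V^*$, so it is independent of $A_i$. These stages thus contribute at most
\[
 C\sum_{i=1}^I\E A_i\;\sum_{x\in Q'}\PP(\gamma_x\text{ meets }V^*).
\]
The last probability is $O(\pi_2(u))$ for the outer wall. For the inner wall, $\gamma_x$ must reach distance $|x|/4$ from $x$ and must cross $B(|x|/2)\setminus B(3u)$. By \eqref{arms}, this has probability $O(\pi_2(|x|)^2/\pi_2(u))$. In both cases the sum over $x$ is $O(b^{-c}\delta_r^{-1})$.

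Finally, apply Lemma~\ref{l:short} with $w\asymp2^{-i}u$ and $m=\lceil2^{i/2}\rceil$. Since $\delta_w\lesssim4^i\delta_u$, we have $\kappa_{i-1}/(m^2\delta_w)\gtrsim2^i$. Hence
\[
 \E A_i\le e^{-c2^i}+C2^ie^{-c2^{i/2}},
\]
which is summable in $i$.
\end{proof}

\begin{proposition}\label{p:ent}
For large $L$, $\cD\ge c\log L$.
\end{proposition}

\begin{proof}
We choose a small $\varepsilon$, then a large $K$, and then let $L$ be large. If $\cD>\varepsilon^2\log L$, there is nothing to prove. Otherwise let $r_k=K^{2k}$ for $1\le k\le J$, where $J=\lfloor\log L/(4\log K)\rfloor$. Let $Q_k$ be the square of side $r_k$ given by Lemma~\ref{l:res}. Then $N=\sum_kf_{Q_k}$ satisfies
\begin{equation}\label{Nlow}
 \E[\hat\rho(o)N]\ge c_1\varepsilon J .
\end{equation}
We show that $\E e^N\le\exp(C_1\varepsilon^2J)$, with $C_1$ independent of $\varepsilon$ and $K$.

Divide the links into blocks. Block $0$ is $B(K)$, and block $i\ge1$ is $B(K^{2i+1})\setminus B(K^{2i-1})$. The first block whose outer radius exceeds $L/4$ is enlarged to contain all remaining links. For $j\ge1$, let $\Gamma_{k,j}=\Gamma_{Q_k}^b$ with $b=K^{2j-1}$. This operator depends only on the blocks with index in $[k-j+1,k+j-1]$, and it equals $\Gamma_{Q_k}$ for large $j$. The event
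\[
 E_{k,j}=\bigl\{\delta_{r_k}\|\Gamma_{k,j+1}-\Gamma_{k,j}\|>2^{-j}\bigr\}
\]
depends on the blocks in $[k-j,k+j]$. By Lemma~\ref{l:wall}, its probability is at most $C2^jK^{-cj}$.

Call $k$ bad if $E_{k,j}$ occurs for some $j$, and let $N_{\rm bad}$ be the number of bad indices. By the Vitali covering lemma, there are disjoint intervals $[k-j,k+j]$ for which $E_{k,j}$ occurs and whose total cardinality is at least $N_{\rm bad}/3$. Events belonging to disjoint intervals are independent. Summing over all such families, we find for large $K$
\[
 \E e^{2N_{\rm bad}}\le\Bigl(1+C\sum_{j\ge1}e^{6(2j+1)}2^jK^{-cj}\Bigr)^J\le e^{\varepsilon^2J}.
\]

The variables $\tilde f_k=\min\{1,(\varepsilon\delta_{r_k}\|\Gamma_{k,1}\|)^2\}$ are independent, and $\E\tilde f_k\lesssim\varepsilon^2$. Hence $\E\exp(4\sum_k\tilde f_k)\le\exp(C\varepsilon^2J)$. If $k$ is not bad, then $\delta_{r_k}\|\Gamma_{Q_k}-\Gamma_{k,1}\|\le1$, and so $f_{Q_k}\le2\tilde f_k+2\varepsilon^2$. Thus
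\[
 N\le2\sum_k\tilde f_k+2\varepsilon^2J+N_{\rm bad},
\]
and the Cauchy--Schwarz inequality gives the claimed bound on $\E e^N$.

The entropy inequality and \eqref{Nlow} now yield
\[
 \cD\ge\E[\hat\rho(o)N]-\log\E e^N\ge(c_1\varepsilon-C_1\varepsilon^2)J .
\]
It suffices to take $\varepsilon\le c_1/(2C_1)$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:IPR} and \ref{t:ent}}

Split the spectral sum in \eqref{rho} as $\rho=\rho^{\le}+\rho^>$, according to whether $\theta_k\le\Lambda\eta$. Write $\|\cdot\|_q$ for the $L^q(\PP)$ norm at a fixed link. If $2^{j-1}\eta<\theta\le2^j\eta$, then $P_\eta(\theta)\lesssim2^{-j}P_{2^j\eta}(\theta)$. By \eqref{weyl} and \eqref{basic}, we obtain for $q=1,2,3$
\begin{equation}\label{tail}
 \|\rho^>\|_q\lesssim\sum_{2^j\ge\Lambda}2^{-j}\|\rho_{2^j\eta}\|_q\lesssim\Lambda^{-c}\|\rho\|_q ,
\end{equation}
with constants independent of $\Lambda$.

\begin{proof}[Proof of Theorem \ref{t:IPR}]
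Fix $\Lambda$ so large that $\|\rho^>\|_q\le\|\rho\|_q/4$. Within the window $P_\eta(\theta_k)\asymp1/\eta$, so
\begin{equation}\label{window}
 \eta\rho^\le(x)\asymp\sum_{\theta_k\le\Lambda\eta}p_k(x).
\end{equation}
Summing over $x$ and using \eqref{basic}, we get $\E n_\Lambda\asymp1$ and $\E n_\Lambda^2\lesssim1$.

We claim that for $q=2,3$
\begin{equation}\label{claim}
 \E\sum_{\theta_k\le\Lambda\eta}I_q(p_k)\asymp M\eta^q\,\E\rho^q .
\end{equation}
By \eqref{weyl} and \eqref{basic}, the right side is of order $\delta_L$ for $q=2$ and $L^2\delta_L^3$ for $q=3$. So \eqref{claim} proves the theorem. Its upper bound follows from \eqref{window} and $\sum_kp_k^q\le(\sum_kp_k)^q$.

For the lower bound we control the number of levels by a finite-rank argument in the spirit of \cite{Minami}. Let $n'$ be the value of $n_\Lambda$ when $h_x$ is replaced by $1$. This is a perturbation of rank at most two, so $|n'-n_\Lambda|\le2$. Also $n'$ does not depend on $h_x$. By \eqref{weyl}, for $m\ge10$,
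\begin{align*}
 \E[\rho(x)^3;\,n_\Lambda>m]&\le\PP(n'>m-2)\le\PP(n_\Lambda>m-4)\lesssim m^{-2},\\
 \E[\rho(x)^2;\,n_\Lambda>m]&\le\E[\rho(x);\,n'>m-2]\le\frac1M\E\Bigl[\sum_y\rho(y);\,n_\Lambda>m-4\Bigr]\lesssim m^{-1}\E\rho^2 .
\end{align*}
The last step uses the Cauchy--Schwarz inequality and \eqref{basic}. For a large constant $m$ it follows that $\|\rho^\le\one_{n_\Lambda\le m}\|_q\ge\|\rho\|_q/2$. On the event $n_\Lambda\le m$, \eqref{window} gives
\[
 (\eta\rho^\le(x))^q\lesssim m^{q-1}\sum_{\theta_k\le\Lambda\eta}p_k(x)^q .
\]
Taking expectations and summing over $x$ proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ent}]
Jensen's inequality gives $\langle\Ent\rangle\ge-\log\langle I_2\rangle$, which is the lower bound.

For the upper bound, put $\omega_k=P_\eta(\theta_k)/(M\,\E\rho)$ and $W=\sum_k\omega_k$. By \eqref{basic}, $\omega_k\lesssim1$ and $\E W^2\lesssim1$. The ratio $\hat\rho(x)/W$ is a convex combination of the numbers $Mp_k(x)$, with coefficients $\omega_k/W$. Apply the convexity of $t\log t$ and average over $x$. This gives
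\[
 \cD\le\E\sum_k\omega_k\bigl(\log M-\Ent(p_k)\bigr)+\E[W\log W].
\]
The last term is bounded. By \eqref{tail}, the terms with $\theta_k>\Lambda\eta$ contribute at most $C\Lambda^{-c}\log M$. For large $\Lambda$, Proposition~\ref{p:ent} therefore gives
\[
 \E\sum_{\theta_k\le\Lambda\eta}\bigl(\log M-\Ent(p_k)\bigr)\ge c\log L .
\]
Dividing by $\E n_\Lambda\asymp1$ completes the proof.
\end{proof}

\section{Discussion and outlook}

The theorems separate two effects at the spin quantum Hall transition. The participation sums $I_2$ and $I_3$ have the same order as for a vector spread uniformly over a randomly chosen percolation hull. The entropy is not given by such a formula. Its deficit arises either because the mass is already concentrated on an intermediate scale, or because resonances accumulate over many scales. These are the two cases in the proof of Proposition~\ref{p:ent}.

Several questions remain open. Theorems~\ref{t:IPR} and \ref{t:ent} concern disorder averages. We obtain a set of $L^{2-c}$ links carrying a positive fraction of the mass with positive probability, not almost all of the mass with high probability. We have not proved the expected strict inequality $D_1>D_2$, nor the existence of the exponents $D_q$ for general $q$. The bound \eqref{lossup} holds for any unitary network, but the proof also uses \eqref{G2} for the mean absorption and for the decoupling. A substitute for that formula would be needed to treat the integer quantum Hall transition.

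\appendix
\section{Appendix}

Throughout, $s=1/2$. Let $\pi_2(r,R)$ be the probability that some loop crosses $B(R)\setminus B(r)$ in the plane. Up to constants, $\pi_2(R)$ and $\pi_2(r,R)$ are the probabilities of having one open and one dual arm. We use the Russo--Seymour--Welsh (RSW) estimates, arm separation and gluing, together with the following standard consequences \cite{Kesten87,Nolin}. For $1\le r\le R$,
\begin{equation}\label{arms}
 \pi_2(R)\asymp\pi_2(r)\pi_2(r,R),\qquad(r/R)^{1-c}\lesssim\pi_2(r,R)\lesssim(r/R)^c .
\end{equation}
Moreover, the maximal number of disjoint loop segments crossing $B(2r)\setminus B(r)$ has bounded mean. The lower bound in \eqref{arms} follows from the five-arm estimate $\pi_5(r,R)\asymp(r/R)^2$, Reimer's inequality $\pi_5\lesssim\pi_2^2\pi_1$, and the polynomial decay of the one-arm probability $\pi_1$. From \eqref{arms} we get
\begin{equation}\label{deltas}
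 (R/r)^{1+c}\lesssim\delta_r/\delta_R\lesssim(R/r)^{2-c}.
\end{equation}
Events inside a box of radius at most $L/4$ have the same probability on the torus as in the plane.

\begin{lemma}\label{l:perc}
On the torus, for large $L$ and $1\le R\le L$, the following hold.
\begin{enumerate}
\item[(a)] $\PP(x\sim y)\lesssim\pi_2(|x-y|)^2$ and $\sum_{|y|\le R}\pi_2(|y|)^2\lesssim R^2\pi_2(R)^2$.
\item[(b)] $\E\sum_x\ell_x\lesssim\delta_L^{-2}$, $\E\sum_x\ell_x^2\lesssim\delta_L^{-3}$ and $\E(\sum_x\ell_x)^2\lesssim\delta_L^{-4}$.
\item[(c)] $\E\min(1,\kappa\ell)\lesssim\pi_2(R)(1+\kappa/\delta_R)$ for all $\kappa>0$.
\item[(d)] Call a loop \emph{long} if its diameter is at least $L/8$ and its length lies in $[c_0/\delta_L,1/(c_0\delta_L)]$. For a small constant $c_0$, we have $\PP(\gamma_x\text{ is long})\gtrsim\pi_2(L)$. The mean number of long loops meeting a square of side $r\le\sqrt L$ is $O(\pi_2(L)/\pi_2(r))$.
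\end{enumerate}
In particular, $\E\ell^j\asymp\pi_2(L)\delta_L^{-j}$ for $j=1,2$.
\end{lemma}

\begin{proof}
(a) The first bound follows by independence of the boxes of radius $|x-y|/3$ around $x$ and $y$. The second follows by summing \eqref{arms} over dyadic shells.

(b) For links $x_1,\dots,x_k$, let $d_i$ be the distance from $x_i$ to the nearest other one, with $d_1=L$ if $k=1$. Put $P_k=\prod_i\pi_2(d_i)$. The three quantities are sums, over $k=2,3,4$ links respectively, of probabilities of events which force each $\gamma_{x_i}$ to reach distance $d_i$. As in (a), these probabilities are $O(P_k)$.

Suppose $x_{k-1},x_k$ is a closest pair. Deleting $x_k$ changes $d_1,\dots,d_{k-2}$ by at most a factor $2$, and changes $d_{k-1}$ to some $d'\ge d_k$. So $P_k\lesssim P_{k-1}\pi_2(d_k)^2/\pi_2(d')$. By (a), summing over $x_k$ produces a factor $O(1+d'^2\pi_2(d'))=O(1/\delta_L)$. Since $\sum P_1\asymp1/\delta_L$, induction gives $\sum P_k\lesssim\delta_L^{-k}$.

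(c) The loop $\gamma_o$ leaves $B(R/4)$ with probability $O(\pi_2(R))$. On the complementary event, $\ell\le|\gamma_o\cap B(R)|$, whose mean is $O(R^2\pi_2(R)^2)$ by (a).

(d) The loop $\gamma_x$ has diameter at least $L/8$ with probability of order $\pi_2(L)$. The mean number of loops of such diameter is bounded, since each crosses one of a bounded number of annuli. By transitivity, $\gamma_x$ has such a diameter and length below $c_0/\delta_L$ with probability $O(c_0/(M\delta_L))=O(c_0\pi_2(L))$. By (b) and Markov's inequality, its length exceeds $1/(c_0\delta_L)$ with probability $O(c_0\pi_2(L))$. This proves the first claim.

For the second claim, assume that the square lies in $B(r)$. The number in question is at most the number of crossings of $B(2r)\setminus B(r)$, multiplied by the indicator that $B(L/20)\setminus B(4r)$ is crossed. These two factors are independent, and \eqref{arms} applies.
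\end{proof}

\begin{lemma}\label{l:short}
Let $10\le w\le u$ and $u+w\le L/4$. Let $\ell^*$ be the smallest number of links in a loop segment crossing $B(u+w)\setminus B(u)$, with $\ell^*=\infty$ if there is none. For every integer $m\ge1$,
\[
 \PP\Bigl(\ell^*\le\frac c{m^2\delta_w}\Bigr)\lesssim\frac uw\,e^{-cm}.
\]
\end{lemma}

\begin{proof}
If $w/m$ is bounded, the event is empty for small $c$, because $1/\delta_w\le w^2$. So assume that $w'=w/(4m)$ is large.

A crossing of the layer contains a crossing, in the short direction, of one of four rectangles of width $w$ and length $O(u)$. Take this rectangle to lie between the abscissas $0$ and $w$. From a link on its left side, explore the loop forwards or backwards, stopping when it returns to that side or leaves the rectangle. Distinct forward explorations are disjoint, and so are distinct backward ones. Covering the rectangle by $O(u/w)$ annuli shows that the mean number of explorations reaching abscissa $w/2$ is $O(u/w)$. It is therefore enough to bound by $e^{-cm}$ the conditional probability that such an exploration completes a short crossing.

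Consider the lines with abscissas $w/2+2jw'$, $0\le j\le m$. Condition on the exploration up to its first arrival at the $j$th line, $j<m$. We claim that, with conditional probability at least $c$, the loop visits at least $c/\delta_{w'}$ further links before reaching the next line. Since $\delta_{w'}\lesssim m^2\delta_w$, applying the claim for $j=0,\dots,m-1$ proves the lemma.

The explored path is bordered by an open path on one side and by a dual path on the other. Call them its banks, and suppose the open bank is on the left. The half-plane to the right of the tip is unexplored. In this half-plane take a square $Q$ of side $w'/8$, centred at horizontal distance $w'/2$ from the tip. For a link $v$ in the central half of $Q$, let $F_v$ be the event that, within distance $w'$ of the tip, the vertex of $v$ is joined to the open bank by an open path and the face of $v$ is joined to the dual bank by a dual path.

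On $F_v$, these two paths and the banks form a closed curve which the loops can cross only at the tip and at $v$. The starting link is outside this curve, and the curve lies to the left of the next line. So the loop passes through $v$ before reaching that line.

Conditionally on the exploration, we have
\[
 \PP(F_v)\gtrsim\pi_2(w'),\qquad\PP(F_v\cap F_{v'})\lesssim\pi_2(|v-v'|)\pi_2(w').
\]
The upper bound follows from independence and \eqref{arms}, applied to the arms near $Q$.

For the lower bound, arm separation gives, with probability at least $c\pi_2(w')$, an open arm from $v$ landing on the top of $Q$ and a dual arm landing on its bottom. The explored path, continued by the horizontal ray from its tip, divides the half-plane of positive abscissas into an upper and a lower part. Near the tip, the upper part borders only the open bank and the lower part only the dual bank. Extend the open arm counterclockwise around the tip, and the dual arm clockwise, along corridors of width comparable to $w'$, until they meet their banks. The two extensions use disjoint sets of unexplored edges. By RSW and the generalized FKG inequality \cite[Lemma 13]{Nolin}, they cost only a constant factor.

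Thus $\sum_v\one_{F_v}$ has conditional mean at least $c/\delta_{w'}$ and, by \eqref{arms}, second moment at most $C/\delta_{w'}^2$. The Paley--Zygmund inequality proves the claim.
\end{proof}

\end{document}
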